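\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\var}{var}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Torelli results for compound Du Val singularities]
{Torelli results for the compound Du Val singularities and for all
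singularities of modality at most four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hertling conjectured that an isolated hypersurface singularity, marked or
unmarked, is determined by its Brieskorn lattice together with its Milnor
lattice and Seifert form. Gauss and Hertling completed the proof for
modality $\leq 2$. Here both conjectures are proved for every singularity
which is stably equivalent to an isolated compound Du Val threefold
singularity. This class contains all singularities of modality $\leq 4$,
and singularities of corank $2$ and $3$ of arbitrarily large modality. The
proof treats all of them at once. It recovers the multiplication in the
Jacobi algebra from an identity for the tau function of a loop group.
For arbitrary singularities the conjectures remain open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{c1}

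\subsection{Earlier work}
Hertling proposed a global Torelli conjecture for isolated hypersurface
singularities in \cite{He93} and extended it to marked singularities in
\cite{He11}. The infinitesimal statement holds in general
\cite{Sa91}\cite[Theorem 12.8]{He02}. There are global results for cubics
in $\P^3$ and for Brieskorn--Pham singularities with coprime exponents
\cite{He98}, and a generic result for semiquasihomogeneous singularities
\cite{He02b}.

The closest predecessor of this paper is the theorem of Gauss and Hertling
\cite[Theorem 1.2]{GH18}, which builds on \cite{He11} and \cite{GH17}:
both conjectures hold for modality $\leq 2$. Its proof runs through
Arnold's lists and computes, family by family, the period map and the
automorphism group of the Milnor lattice. We replace these computations by
one argument which applies to a much larger class.

\subsection{Notions, conjectures and results}
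By a {\it singularity} we mean a holomorphic germ
$f:(\C^{n+1},0)\to(\C,0)$ with an isolated critical point. As in
\cite{GH18}, $Ml(f)$ is its Milnor lattice, $L$ the Seifert form and
$H_0''(f)$ the Brieskorn lattice. A coordinate change $\varphi$ with
$f=g\circ\varphi$ induces an isomorphism $\varphi_{hom}:Ml(f)\to Ml(g)$.

Fix a singularity $f_0$. A {\it marked singularity} $(f,\pm\iota)$ consists
of a member $f$ of the $\mu$-homotopy class of $f_0$ and an isomorphism
$\iota:(Ml(f),L)\to(Ml(f_0),L)$, given up to sign. Their right equivalence
classes form a space $M_\mu^{mar}(f_0)$. Transporting $H_0''(f)$ with
$\iota$ gives a period map $BL:M_\mu^{mar}(f_0)\to D_{BL}(f_0)$ to a
classifying space. It is equivariant for the group $G_{\mathbb Z}$ of
automorphisms of $(Ml(f_0),L)$.

\begin{conjecture}[\cite{He11}, \cite{He93}]\label{t1.1}
(a) $BL$ is injective.

(b) The induced map between the quotients by $G_{\mathbb Z}$ is injective.
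\end{conjecture}

Part (a) implies part (b). A singularity $f:(\C^4,0)\to(\C,0)$ is
{\it compound Du Val} (cDV) if its restriction to some smooth hypersurface
through $0$ is a simple (ADE) singularity. A singularity in any number of
variables is {\it of cDV type} if it is stably equivalent to a cDV
singularity. Our main result does not even assume that the two
singularities are $\mu$-homotopic.

\begin{theorem}\label{t1.2}
Let $f$ and $g$ be cDV singularities. Let $\psi:(Ml(f),L)\to(Ml(g),L)$ be
an isomorphism with $\psi^*H_0''(g)=H_0''(f)$. Then there is a coordinate
change $\varphi$ with $f=g\circ\varphi$ and $\psi=\pm\varphi_{hom}$.
\end{theorem}

\begin{theorem}\label{t1.3}
Both parts of conjecture \ref{t1.1} are true if $f_0$ is of cDV type.
In particular they are true for all singularities of modality $\leq 4$,
for all singularities of corank $3$ and modality $\leq 9$, and for all
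singularities of corank $\leq 2$.
\end{theorem}

Table \eqref{1.1} lists the singularities which are {\it not} of cDV type,
after splitting off the Morse part (see \cite{Re87} and section \ref{c7}).
We do not prove the conjectures for them.
\begin{equation}\label{1.1}
\begin{array}{ll}
\textup{singularity} & \textup{modality}\\ \hline
\textup{corank}\geq 4 & \geq 5\\
\textup{corank }3\textup{ and multiplicity}\geq 4 & \geq 10\\
x^3+a(y,z)x+b(y,z),\quad \ord a\geq 4,\ \ord b\geq 6 & \geq 21
\end{array}
\end{equation}

The proof of theorem \ref{t1.2} has three parts.
\begin{list}{}{}
\item[(1)] Abelian integrals and $\psi$ give a map $\nu$ from a punctured
surface, attached to $f$, to a loop Grassmannian, attached to $g$.
\item[(2)] Because $\psi$ respects the Seifert form, $\nu$ has the smallest
possible degree. This forces a quadratic identity, which says that $\psi$
respects the multiplication in the Jacobi algebras.
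\item[(3)] The same argument for first order deformations produces
$\varphi$.
\end{list}

Several ideas come from elsewhere. Part (2) is modelled on Matsusaka's
characterization of Jacobians by curves of minimal class \cite{Ma59} and on
Fay's identities \cite{Fa73}. The description of ADE fibrations by cameral
covers is that of \cite{DDP07}. The passage from such covers to loop
Grassmannians and tau functions follows \cite{SW85} and \cite{BF01}.
Part (3) ends with the homotopy method, as used for the Mather--Yau theorem
and its version for right equivalence \cite{Sch83}.

\subsection{Structure of the paper}
{\bf Section \ref{c2}} collects the Lie theory and computes the quadratic
identity. {\bf Section \ref{c3}} reviews Brieskorn lattices and extends
$\psi$ to first order deformations. {\bf Section \ref{c4}} studies the
Abelian integrals of a cDV singularity. {\bf Section \ref{c5}} constructs
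$\nu$ and determines its degree. {\bf Section \ref{c6}} proves theorem
\ref{t1.2}, and {\bf section \ref{c7}} proves theorem \ref{t1.3}.

\section{Tau functions on a loop Grassmannian}\label{c2}

\noindent
Let $\g$ be a simple Lie algebra of type A, D or E and rank $r$, and let
$G$ be its adjoint group. Fix a Cartan subalgebra $\h$ with Weyl group $W$,
and opposite maximal unipotent subgroups $G_\pm$. The invariant form
$(\ ,\ )$ is normalized so that roots have square $2$. It identifies $\h$
with $\h^*$. Let $\theta$ be the highest root, and let $e_\pm$ be root
vectors for $\pm\theta$ with $(e_+,e_-)=1$. Then
\begin{equation}\label{2.1}
[e_-,[e_-,\xi]]=-2(e_-,\xi)\,e_-\qquad\textup{for }\xi\in\g.
\end{equation}

Let $D=\{|\zeta|\leq 2\rho\}$ be a disc. Let $LG$ be the group of smooth
loops $\p D\to G$, and $L^+G$ the subgroup of loops which extend
holomorphically over $D$. The points of $LG/L^+G$ are the holomorphic
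$G$-bundles on $D$ with a trivialization on $\p D$. Denote by $\Gr$ the
component of the base point $o$. The loop algebra has the central extension
$$[\xi\zeta^m,\eta\zeta^n]=[\xi,\eta]\zeta^{m+n}+m\,\delta_{m+n,0}(\xi,\eta).$$
Its basic module has a generator $v$ which is killed by $\g[\zeta]$, and a
covector $v^*$ which is killed by $\g[\zeta^{-1}]$, with $v^*(v)=1$.
We use two standard facts \cite[Chapters 4, 8, 11]{PS86}.

\begin{list}{}{}
\item[(G1)] The Pl\"ucker map $y\,o\mapsto \C\,yv$ from $\Gr$ to the
projective space of a completion of the basic module is holomorphic and
equivariant. Let $\DD$ be the dual of the tautological line bundle. The
matrix coefficients $v^*(Uyv)$, for $U$ in the enveloping algebra of
$\g[\zeta]$, are holomorphic sections of $\DD$ without common zero.
\item[(G2)] Let $N$ be a compact oriented surface. A map
$(N,\p N)\to(\Gr,o)$ gives a $G$-bundle on $N\times D$, trivialized on the
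boundary. The degree of $\DD$ on $N$ is $\int_{N\times D}c_2$, where
$c_2\in H^4(BG,\Q)$ is the class which restricts to $-\frac12(c_1,c_1)$ on
the maximal torus.
\end{list}

Let $\tau,\tau_1,\tau_2$ be the sections of $\DD$ given by
$$U=1,\qquad U=e_-\zeta,\qquad U=(e_-\zeta^2)^2.$$

\begin{lemma}\label{t2.1}
Let $\Xi=\alpha\gamma+O(\alpha^2)$ be a family of loops in $\g$,
holomorphic in a parameter $\alpha$. Put
$\phi_n=\frac1{2\pi i}\oint\zeta^n(e_-,\gamma)\,d\zeta$.
At the point $\exp(\Xi)\,o$ we have $\tau\neq0$ for small $\alpha$, and
$$\tau_1/\tau=\alpha\,\phi_0+O(\alpha^2),\qquad
\tau_2/\tau=2\alpha^2(\phi_1^2-\phi_0\phi_2)+O(\alpha^3).$$
\end{lemma}

\noindent{\bf Proof:}
We expand the exponential and write $\langle U\rangle=v^*(Uv)$. For loops
$\xi=\sum\xi_k\zeta^k$ and $\eta$ we have $\langle\xi\rangle=0$ and
$\langle\xi\eta\rangle=\sum_{k>0}k(\xi_k,\eta_{-k})$. This gives the claims
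on $\tau$ and $\tau_1$.

Put $y_k=(e_-,\gamma_k)$, $\gamma'=\zeta^2[e_-,\gamma]$ and
$\gamma''=-2\zeta^4(e_-,\gamma)e_-$. By \eqref{2.1}, in the central
extension
$$[e_-\zeta^2,\gamma]=\gamma'+2y_{-2},\qquad [e_-\zeta^2,\gamma']=\gamma''.$$
Hence $\langle(e_-\zeta^2)^2\gamma\rangle=0$ for every loop $\gamma$, so
$\tau_2$ has no term linear in $\Xi$. With $P_j=y_{j-2}\,y_{-j-2}=P_{-j}$,
\begin{align*}
\langle(e_-\zeta^2)^2\gamma^2\rangle
&=\langle\gamma''\gamma\rangle+\langle\gamma\gamma''\rangle
+2\langle\gamma'\gamma'\rangle+8y_{-2}^2\\
&=-2\sum_{j\geq-1}(j+2)P_j-2\sum_{j\geq3}(j-2)P_j+4\sum_{j\geq1}jP_j+8P_0\\
&=4(P_0-P_1)=4(\phi_1^2-\phi_0\phi_2).\tag*{$\Box$}
\end{align*}

\begin{lemma}\label{t2.2}
Let $|s|<2\rho$ and $k\in L^+G$, and put $e=\Ad k(s)\,e_+$. The Pl\"ucker
line of $k(\zeta)(\zeta-s)^{-\theta}\,o$ is spanned by
$$\big((k^{-1}k')(s),e_+\big)\,v+\frac{e}{\zeta-s}\,v.$$
\end{lemma}

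\noindent{\bf Proof:}
Put $\xi=e_+/(\zeta-s)$. Translating the relation $(e_+\zeta^{-1})^2v=0$ of
the basic module gives $\xi^2v=0$, so $\exp(u\xi)v=v+u\xi v$. A calculation
in $SL_2$ gives
$$\exp(u\xi)\,o=\exp\big(u^{-1}(\zeta-s)e_-\big)\,(\zeta-s)^{-\theta}\,o.$$
Letting $u\to\infty$ proves the case $k=1$. In general use $kv=v$ and
$k\xi k^{-1}=\Ad(k)\xi+\frac1{2\pi i}\oint(k^{-1}k',\xi)\,d\zeta$.
\hfill$\Box$

\medskip
We also need Kostant's results \cite{Ko63}. Let $\chi=(a_1,\ldots,a_r)$ be
homogeneous basic invariants of $\g$, with $a_r$ of top degree. Let $E$ be
the sum of the simple root vectors, and let $\Phi:\C^r\to\g$ be Kostant's
section of $\chi$, with $\Phi(0)=E$. There is a polynomial map
$n:\h\to G_-$ with
\begin{equation}\label{2.2}
\Phi(\chi(h))=\Ad n(h)\,(E+h).
\end{equation}
The centralizer of $\Phi(a)$ is abelian. The gradients $u_i$ of the $a_i$
at $\Phi(a)$ form a basis of its Lie algebra. For $a=0$ this Lie algebra
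consists of nilpotent elements, and $u_r(0)\in\C^*e_+$.

For regular $h$ we have $\Phi(\chi(h))=\Ad(k)h$ with $k\in n(h)G_+$. We use
$\Ad(k)$ to identify $\h$ with the centralizer. By the chain rule,
\begin{equation}\label{2.3}
\lambda=\sum_i\frac{\p(\lambda,h)}{\p a_i}\,u_i\qquad\textup{for }\lambda\in\h.
\end{equation}

\begin{lemma}\label{t2.3}
The map $\g\to\C^r$, $\xi\mapsto\big((e_-,[\xi,u_i(0)])\big)_i$, is
surjective.
\end{lemma}

\noindent{\bf Proof:}
Otherwise some $u\neq0$ commutes with $E$ and with $e_-$. It is nilpotent.
But $E+e_-$ is regular semisimple \cite{Ko59}, so $u$ is also semisimple,
a contradiction. \hfill$\Box$

\section{Brieskorn lattices and first order deformations}\label{c3}

\noindent
Let $f$ be a cDV singularity. We write $t$ for the coordinate on its
target, $J(f)$ for the Jacobi ideal, $Q(f)=\OO/J(f)$ for the Jacobi
algebra, and $\Omega_f=\Omega^4/df\wedge\Omega^3$. The {\it period section}
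of a $4$-form $\omega$ is
$$[\omega]:\ \delta\longmapsto\int_{\delta(t)}\omega/df,\qquad\delta\in Ml(f).$$
The following facts are reviewed in \cite[section 7]{GH18}.

\begin{list}{}{}
\item[(B1)] The period sections form the free $\C\{t\}$-module $H_0''(f)$
of rank $\mu$. We have $[\omega]=0$ if and only if
$\omega\in df\wedge d\Omega^2$. We have $\p_t[df\wedge\eta]=[d\eta]$, and
$H_0''(f)/\p_t^{-1}H_0''(f)=\Omega_f$.
\item[(B2)] An isomorphism $\psi$ as in theorem \ref{t1.2} commutes with
the monodromies. It induces a bijection $\bar\psi:\Omega_g\to\Omega_f$
which respects Grothendieck's residue pairings.
\item[(B3)] The $V$-graded pieces of $\Omega_f$ are the graded pieces of
the Hodge filtration on the vanishing cohomology. The stabilizer of
$H_0''(f)$ in $G_{\mathbb Z}$ is finite.
\end{list}
A cDV singularity is rational \cite{Re87}, so its spectral numbers are
positive \cite{Sa83}. This means:
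\begin{list}{}{}
\item[(B4)] All periods $[\omega](\delta)$ tend to $0$ as $t\to0$ in a
sector. In particular $\p_t$ is injective on $H_0''(f)$.
\end{list}

Let $A=\C[\e]/(\e^2)$ and $f_\e=f+\e q$ with $q\in\OO$. We define $Q(f_\e)$
and $\Omega_{f_\e}$ as above, using forms with coefficients in $A$. They
are free over $A$. For $\omega=\omega_0+\e\omega_1$, the periods of
$\omega/df_\e$ are, modulo $\e^2$,
\begin{equation}\label{3.1}
[\omega]=[\omega_0]+\e\big([\omega_1]-\p_t[q\omega_0]\big).
\end{equation}
They form an $A\{t\}$-module $H_0''(f_\e)$. Forms which give a basis of
$H_0''(f)$ also give a basis of $H_0''(f_\e)$.

\begin{lemma}\label{t3.1}
Let $f,g,\psi$ be as in theorem \ref{t1.2}. Let $f_\e=f+\e q$ and
$g_\e=g+\e q'$, and suppose
\begin{equation}\label{3.2}
\bar\psi(q'\varpi)=q\,\bar\psi(\varpi)\qquad\textup{for all }\varpi\in\Omega_g.
\end{equation}
Then $\psi^*H_0''(g_\e)=H_0''(f_\e)$. The map $\psi^*$ induces an
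$A$-linear bijection $\bar\psi_\e:\Omega_{g_\e}\to\Omega_{f_\e}$ which
lifts $\bar\psi$ and carries multiplication by $g_\e$ to multiplication by
$f_\e$.
\end{lemma}

\noindent{\bf Proof:}
By \eqref{3.1} and (B1), $H_0''(f_\e)$ consists of the sections
$y-\e\p_ty'$ with $y,y'\in H_0''(f)$ and $y'=qy$ in $\Omega_f$. This gives
the first claim.

Suppose $\p_t[\omega]=0$. Then $[\omega_0]=0$ by (B4). After subtracting a
form $df_\e\wedge d\eta$ we have $\omega_0=0$, and then $[\omega_1]=0$.
So $\omega\in df_\e\wedge d\Omega^2$. Together with
$\p_t[df_\e\wedge\eta]=[d\eta]$ this shows
$$\Omega_{f_\e}=H_0''(f_\e)\big/\{y\,|\,\p_ty\in H_0''(f_\e)\}.$$
The remaining claims follow, as $\psi^*$ commutes with $t$ and $\p_t$.
\hfill$\Box$

\section{Abelian integrals for compound Du Val singularities}\label{c4}

\noindent
Let $f$ be a cDV singularity and $f_\e=f+\e q$. Call $s\in\m-\m^2$ a
{\it Du Val coordinate} if $f|_{s=0}$ is simple. This is a nonempty open
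condition on a finite jet of $s$. Let
$$F(x,a)=F_0(x)+\sum_{i=1}^ra_im_i(x),\qquad x\in\C^3,\quad m_r=1,$$
be the quasihomogeneous miniversal unfolding of $f|_{s=0}$. By versality
there are coordinates $(x,s)$, with $x$ depending on $\e$, such that
\begin{equation}\label{4.1}
f_\e=F(x,a(s,\e)).
\end{equation}
Call $s$ {\it good} if, for small $s\neq0$, the function $f(\cdot,s)$ has
only nondegenerate critical points, and these have distinct values.

\begin{lemma}\label{t4.1}
Every Du Val coordinate is congruent to a good one modulo any given power
of $\m$.
\end{lemma}

\noindent{\bf Proof:}
For general $c\in\C^r$ the curve $a(s,0)+s^lc$ does not lie in the
bifurcation set of $F$. For large $l$, finite determinacy shows that
$F(x,a(s,0)+s^lc)$ differs from $f$ by a coordinate change which is the
identity to high order. \hfill$\Box$

\medskip
Fix a good coordinate $s$. From now on we mostly drop $\e$ from the
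notation. Constructions away from the singular point make sense for all
small complex $\e$, and we read them modulo $\e^2$. So spaces and functions
are defined over $A$. Topological statements refer to $\e=0$.

For $a$ outside the discriminant, $H_2(\{F(\cdot,a)=0\})$ with minus the
intersection form is the root lattice of a Lie algebra $\g$ as in section
\ref{c2}. Define $h\in\h$ by $(\lambda,h)=\int_\lambda dx/dF$. The map
$a\mapsto h$ identifies the parameter space with $\h/W$, and the two
discriminants correspond \cite{Lo75}. So we take the $a_i$ as our basic
invariants. The formula for the Gauss--Manin connection gives
\begin{equation}\label{4.2}
\frac{\p(\lambda,h)}{\p a_i}=\frac{\p}{\p a_r}\int_\lambda\frac{m_i\,dx}{dF}.
\end{equation}

Put $b(s,t)=a(s)-(0,\ldots,0,t)$. The Milnor fiber $X_t$ of $f$ is fibered
by $s$ into the surfaces $Y_{s,t}=\{F(\cdot,b(s,t))=0\}$, which we cut off
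by a fixed ball. They are singular over a curve $\Delta$ in the
$(s,t)$-plane. As $s$ is good, $Y_{s,t}$ has exactly one node for
$(s,t)\in\Delta-\{0\}$, and $\p_t$ is transversal to $\Delta$ there. We fix
a small $\rho$ and let $t$ vary in a disc so small that $\Delta$ stays in
$|s|<\rho/2$.

Let $W_\theta\subset W$ be the stabilizer of $\theta$. Define the
{\it root surface} $R$ and a function $\alpha$ on it by
$$R=\{(s,t,h\bmod W_\theta)\,|\,\chi(h)=b(s,t)\},\qquad\alpha=(\theta,h).$$
Over the complement of $\Delta$, a point of $R$ is a triple
$(s,t,\lambda)$ with $\lambda\in H_2(Y_{s,t})$ a root, and
$\alpha=\int_\lambda dx/dF$. We write $0$ for the unique point of $R$ over
the origin.

\begin{lemma}\label{t4.2}
(a) Holomorphic functions on $R-\{0\}$ extend to $R$.

(b) $R-\{0\}$ is smooth (over $A$), and $t$ is a submersion on it.

(c) The divisor $\{\alpha=0\}\subset R$ is isomorphic to the polar curve
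$C=\{\p_xf_\e=0\}$. In particular $\OO_C/(\p_sf_\e)=Q(f_\e)$.
\end{lemma}

\noindent{\bf Proof:}
$W_\theta$ is generated by reflections, so $\h/W_\theta$ is smooth and is
finite and flat over $\h/W$. Thus $\OO_R$ is a free module over the
functions of $(s,t)$, which gives (a). Over $\Delta-\{0\}$, each local
branch of $R$ is unramified or is obtained by taking the square root of an
equation of $\Delta$. This gives (b). Finally, $\theta^\perp/W_\theta$ and
$\{F=\p_xF=0\}$ are both smooth, and both are finite and birational over
the discriminant. So both are its normalization. Pulling back by $b$ gives
(c). \hfill$\Box$

\medskip
Let $t\neq0$ and $(s,t)\notin\Delta$. There is an exact sequence
$$0\to H_3(X_t)\to H_3(X_t,Y_{s,t})\stackrel{\p}{\to}H_2(Y_{s,t})\to0.$$
The middle group is generated by the Lefschetz thimbles of $s|_{X_t}$. For
$\omega=w\,dx\,ds$ and $\kappa\in H_3(X_t,Y_{s,t})$ put
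$I_\omega(\kappa)=\int_\kappa\omega/df$. For a thimble with vanishing root
$\lambda$ this is the integral of $\int_\lambda w\,dx/dF$ along a path from
$\Delta$ to $s$. The derivative $\p_t$ is always taken at fixed $s$.

For $p=(s,t,\lambda)\in R$ put $K_p=\{\kappa\,|\,\p\kappa=\lambda\}$. This
is a torsor under $H_3(X_t)$. For $p$ near $C-\{0\}$ it contains the short
thimble $\kappa_0$. For fixed $s\neq0$ and $|t|\ll|s|$, one turn of $t$
around $0$ changes $\kappa$ by an element $\var\kappa\in Ml(f)$.

\begin{lemma}\label{t4.3}
(a) $K$ extends to a locally constant torsor on $R-\{t=0\}$. The functions
$I_\omega(\kappa)$ and $\p_tI_\omega(\kappa)$ are locally holomorphic
there. Along $C-\{0\}$,
\begin{equation}\label{4.3}
\p_tI_\omega(\kappa_0)=-\alpha\cdot\frac{w}{\p_sf_\e}\Big|_C+O(\alpha^2).
\end{equation}

(b) For $\e=0$ and fixed $s\neq0$, $I_\omega(\kappa)$ is bounded as
$t\to0$ in a sector.

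(c) The map $\var:H_3(X_t,Y_{s,t})\to Ml(f)$ is surjective.
\end{lemma}

\noindent{\bf Proof:}
(a) Near a point of $\Delta-\{0\}$ let $\beta$ be the vanishing root and
$\kappa_\beta$ the short thimble. The local monodromy is
$\kappa\mapsto\kappa-(\p\kappa,\beta)\kappa_\beta$, so $K$ extends. The
function $(\beta,h)^2$ is an equation of $\Delta$. By the Morse lemma,
$I_\omega(\kappa_\beta)$ is $(\beta,h)^3$ times a holomorphic function of
$(s,t)$. The class $\kappa-\frac12(\p\kappa,\beta)\kappa_\beta$ is
invariant, and its integral is bounded, hence holomorphic in $(s,t)$. This
proves the holomorphy.

Along $C-\{0\}$ we have $\p_sI_\omega(\kappa_0)=w|_C\,\alpha+O(\alpha^2)$.
The curve $\Delta$ has slope $dt/ds=\p_sf_\e|_C$. This gives \eqref{4.3}.

(b) The integrals $\int_\lambda w\,dx/dF$ over roots form a holomorphic
function on $R-\{0\}$. They are bounded by lemma \ref{t4.2} (a). Join $s$
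to the critical values of $s|_{X_t}$ by segments, with small detours around
critical values lying on them. The thimbles over these paths form a basis,
and their integrals are bounded. The critical values are Puiseux series in
$t$. So a sector splits into finitely many connected semianalytic sets on
which the isotopy type of this system of paths is constant. On each of them
$\kappa$ has constant coordinates.

(c) Write $Y=Y_{s,t}$. The classical variation
$H_3(X_t,\p X_t)\to H_3(X_t)$ is an isomorphism \cite[ch.~2]{AGV88}. The
boundary $\p X_t$ is an open book with page $Y$, so
$H_2(\p X_t,Y)\cong H_1(Y,\p Y)\cong H^3(Y)=0$. Hence $H_3(X_t,Y)$ maps
onto $H_3(X_t,\p X_t)$. \hfill$\Box$

\begin{lemma}\label{t4.4}
Consider the situation of lemma \ref{t3.1}, with good coordinates $s$ for
$f$ and $z$ for $g$. Let $\omega$ and $\omega'$ be forms for $f_\e$ and
$g_\e$ with $[\omega]=\psi^*[\omega']$. Let $\kappa$ and $\kappa'$ be
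relative cycles at fixed values $s\neq0$ and $z\neq0$, with
$\var\kappa'=\psi(\var\kappa)$. Then
$\Lambda=I_\omega(\kappa)-I_{\omega'}(\kappa')$ extends holomorphically to
$t=0$.
\end{lemma}

\noindent{\bf Proof:}
The hypotheses say that $\Lambda$ is single-valued. In the coordinates
\eqref{4.1}, formula \eqref{3.1} holds for the fiber integrals, and so for
relative cycles. Thus $\Lambda=\Lambda_0+\e(\Lambda_1-\p_t\Lambda_2)$,
where each $\Lambda_j$ is a difference of integrals for $\e=0$. By lemma
\ref{t4.3} (b) the $\Lambda_j$ are bounded in sectors. So $\Lambda_0$ is
holomorphic, and $\Lambda_1-\p_t\Lambda_2$ has at most a simple pole. Its
integral over a circle $|t|=\eta$ is $O(\eta)$ minus the increment of
$\Lambda_2$. This increment is a difference of periods over closed cycles.
It tends to $0$ by (B4), so the residue vanishes. \hfill$\Box$

\section{An Abel map to the loop Grassmannian and its degree}\label{c5}

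\noindent
We stay in the situation of lemma \ref{t3.1}, with good coordinates $s$ for
$f$ and $z$ for $g$. In this section $R,\alpha,C$ and $K$ belong to $f$.
The data $\g,G,b,m_i$ belong to $g$, and $X'_t$ and $Y'_{z,t}$ are its
fibers. We evaluate $\Phi$ and the $u_i$ at $b(\zeta,t)$, with
$\zeta\in D$.

Let $V$ be a complex space with a function $t$. Consider the $G$-bundles on
$V\times D$ with a trivialization near $V\times\p D$, where all gluing maps
take values in the centralizer of $\Phi$. They have no automorphisms, by
the identity theorem. So their isomorphism classes form a sheaf $\PP$ of
abelian groups on $V$. A section of $\PP$ gives a holomorphic map
$V\to LG/L^+G$. A holomorphic family of loops $\Xi=\sum\Xi_iu_i$ gives a
section $\exp\Xi$ of $\PP$. It is trivial if $\exp\Xi$ extends
holomorphically over $D$.

For $\zeta$ near $\p D$ and $\kappa'\in H_3(X'_t,Y'_{z_1,t})$ with
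$|z_1|\leq\rho$, define
\begin{equation}\label{5.1}
\omega_{i,\zeta}=\frac{m_i\,dx\,dz}{z-\zeta},\qquad
\Xi(\kappa')=\sum_i\p_tI_{\omega_{i,\zeta}}(\kappa')\,u_i.
\end{equation}
The next lemma is a form of Abel's theorem.

\begin{lemma}\label{t5.1}
$\exp\Xi(\kappa')$ extends holomorphically to $D-\{z_1\}$. Near $z_1$ it is
$(\zeta-z_1)^{-\p\kappa'}$ times a holomorphic map to $G$. In particular it
extends over $D$ if $\kappa'$ is closed.
\end{lemma}

\noindent{\bf Proof:}
By additivity we can assume that $\kappa'$ is a thimble with root $\lambda$
over a path from $z_0$ to $z_1$. By \eqref{4.2},
$$\Xi(\kappa')=-\sum_iu_i\int_{z_0}^{z_1}
\frac{\p(\lambda,h)}{\p a_i}\,\frac{dz}{z-\zeta}.$$
By \eqref{2.3} this Cauchy integral jumps by $\pm2\pi i\lambda$ across the
path, so its exponential does not jump. Near $z_1$ it is
$-\lambda\log(\zeta-z_1)$ plus a holomorphic term.

Near $z_0$ the densities are $(z-z_0)^{-1/2}$ times holomorphic functions.
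So there $\Xi(\kappa')$ is $\pm\pi i\lambda$ plus a holomorphic term. Choose
a cocharacter $\lambda_1$ of the adjoint torus with
$(\lambda_1,\lambda)=1$. Then $\frac12\lambda-\lambda_1$ is fixed by the
reflection in $\lambda$, so by \eqref{2.3} it is holomorphic at $z_0$. As
$\exp(2\pi i\lambda_1)=1$, the exponential is holomorphic at $z_0$.
\hfill$\Box$

\medskip
Choose forms $\tilde\omega_{i,\zeta}$ for $f_\e$, holomorphic in $\zeta$,
with
\begin{equation}\label{5.2}
[\tilde\omega_{i,\zeta}]=\psi^*[\omega_{i,\zeta}].
\end{equation}
They exist. Indeed, let forms $\omega_j$ give a basis of $H_0''(f_\e)$, and
write the right hand side as $\sum_jc_{ij}(\zeta,t)[\omega_j]$. By Cramer's
rule the $c_{ij}$ are holomorphic for small $t\neq0$. For each $\zeta$ they
extend to $t=0$ by lemma \ref{t3.1}, so they are holomorphic. Take
$\tilde\omega_{i,\zeta}=\sum_jc_{ij}(\zeta,f_\e)\,\omega_j$.

For $\kappa\in K_p$ put
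\begin{equation}\label{5.3}
\Xi_\psi(\kappa)=\sum_i\p_tI_{\tilde\omega_{i,\zeta}}(\kappa)\,u_i.
\end{equation}

\begin{proposition}\label{t5.2}
$\exp\Xi_\psi$ defines a section of $\PP$ over $R-\{0\}$, and so a
holomorphic map $\nu:R-\{0\}\to\Gr$.
\end{proposition}

\noindent{\bf Proof:}
For $\delta\in H_3(X_t)$, \eqref{5.2} gives
\begin{equation}\label{5.4}
\Xi_\psi(\kappa+\delta)=\Xi_\psi(\kappa)+\Xi(\psi\delta).
\end{equation}
By the lemmata \ref{t4.3} (a) and \ref{t5.1} we get a section over
$\{t\neq0\}$. Its loops are contractible, so $\nu$ has values in $\Gr$.

Near a point of $R-\{0\}$ with $t=0$, the functions $s$ and $t$ are
coordinates and $s\neq0$. By lemma \ref{t4.3} (c) there is a
$\kappa'\in H_3(X'_t,Y'_{\rho,t})$ with $\var\kappa'=\psi(\var\kappa)$. By
lemma \ref{t4.4}, $\Xi_\psi(\kappa)-\Xi(\kappa')$ extends holomorphically
to $t=0$. By lemma \ref{t5.1}, $\exp\Xi(\kappa')$ is the section of $\PP$
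obtained by regluing the trivial bundle near $\zeta=\rho$ with
$(\zeta-\rho)^{-\p\kappa'}$. This section is also defined for $t=0$.
\hfill$\Box$

\medskip
We consider translates $k\nu$, where $k=\exp\big(\sum_{j<l}\xi_j\zeta^j\big)$
with $\xi_j\in\g\otimes A$. Define the form
\begin{equation}\label{5.5}
\varpi_k=\sum_i\big(e_-,\Ad k(z)\,u_i(b(z,g_\e))\big)\,m_i\,dx\,dz.
\end{equation}

\begin{lemma}\label{t5.3}
Pull back $\tau,\tau_1,\tau_2$ by $k\nu$. Then $\hat\tau_1=\tau_1/\alpha$
and $\hat\tau_2=\tau_2/\alpha^2$ are holomorphic on $R-\{0\}$. On $C-\{0\}$
we have $\tau\neq0$ and
\begin{equation}\label{5.6}
\frac{\hat\tau_1}{\tau}=\frac{w_0}{\p_sf_\e},\qquad
\frac{\hat\tau_2}{\tau}=\frac{2(w_1^2-w_0w_2)}{(\p_sf_\e)^2},
\end{equation}
where the $w_n$ are holomorphic and $w_n\,dx\,ds$ represents
$\bar\psi_\e(z^n\varpi_k)$.
\end{lemma}

\noindent{\bf Proof:}
Write $\tilde\omega_{i,\zeta}=\tilde w_{i,\zeta}\,dx\,ds$. Near $C-\{0\}$ we
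have $k\nu=\exp(\Ad(k)\Xi_\psi(\kappa_0))\,o$. By \eqref{4.3}, lemma
\ref{t2.1} applies with
$\gamma=-\sum_i(\tilde w_{i,\zeta}/\p_sf_\e)\Ad(k)u_i$. So
$\phi_n=w_n/\p_sf_\e$ with
$$w_n=-\frac1{2\pi i}\oint\zeta^n\sum_i(e_-,\Ad(k)u_i)\,
\tilde w_{i,\zeta}\,d\zeta.$$
By \eqref{5.2} and Cauchy's formula,
$[w_n\,dx\,ds]=\psi^*[z^n\varpi_k]$. \hfill$\Box$

\medskip
Now put $\e=0$. For $0<|\alpha_0|\ll\rho_1\ll\rho$ consider
$$N=\{p\in R\,|\,\alpha(p)=\alpha_0,\ |s(p)|\leq\rho_1\}.$$
This is a compact Riemann surface with boundary, and $t$ has only simple
zeros on it. Indeed, $\alpha$ has no critical point with $\alpha\neq0$ near
$0$, neither on $R$ nor on the curve $\{t=0\}$. The boundary $\p N$ is
close to $C\cap\{|s|=\rho_1\}$.

So $\nu$ is close to $o$ on $\p N$. Contracting $\Xi_\psi(\kappa_0)$ to $0$
gives a map $(N,\p N)\to(\Gr,o)$. Let $d$ be its degree. It is the number
of zeros of $\tau$ on $N$. This number is the same for $\nu$ and $k\nu$,
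because $k$ fixes $o$ and is homotopic to $1$ in $L^+G$.

The function $\p_sf$ has order $\mu$ on $C$. So \eqref{5.6} and the
argument principle give:
\begin{equation}\label{5.7}
\textup{if $w_0$ is a unit, then $\hat\tau_1$ has $d-\mu$ zeros on $N$.}
\end{equation}

\begin{theorem}\label{t5.4}
$d=\mu$.
\end{theorem}

\noindent{\bf Proof:}
Step 1 expresses $d$ as an intersection number. Step 2 shows that it
depends only on $f$. Step 3 computes it for $g=f$.

\medskip
{\bf Step 1:}
Put $\Sigma=N\times D$, and let $\pi:\tilde\Sigma\to\Sigma$ be the
$W$-cover defined by $\chi(h)=b(\zeta,t)$. By \eqref{2.2}, conjugation with
$n(h)^{-1}$ moves the gluing maps of $\nu$ into the Borel subgroup. This is
clear for regular $h$ and holds everywhere by continuity. Projecting to the
torus gives a $W$-equivariant torus bundle on $\tilde\Sigma$, trivialized
on the boundary. Its Chern class is
$$c\in H^2(\tilde\Sigma,\p\tilde\Sigma;\h_\Q)^W
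=H^2\big(\Sigma,\p\Sigma;(\pi_*\h_\Q)^W\big).$$
By (G2), $d=-\frac12\int_\Sigma(c,c)$.

Let $Z$ be the union of the fibers $X'_{t(p)}$, $p\in N$. As $t$ has simple
zeros on $N$, it is a manifold of real dimension $8$. It maps to $\Sigma$
with fibers $Y'_{\zeta,t}$. The rational cohomology with compact supports
of the interior of these fibers lies in the degrees $2$ and $4$. In degree
$2$ it forms the sheaf $(\pi_*\h_\Q)^W$, with cup product $-(\ ,\ )$. So
the Leray spectral sequence and Poincar\'e duality identify $c$ with a
class in $H_4(Z,\Q)$, and
\begin{equation}\label{5.8}
2d=c\cdot c.
\end{equation}

\medskip
{\bf Step 2:}
Remove from $N$ small discs around the zeros of $t$. Call the result
$N^\circ$ and the new boundary $\p_0$. The parts of $Z$ over these discs
are contractible. Over $N^\circ$, $Z$ is a fibration, and the $H_3(X'_t)$
form a local system $\underline{Ml}(g)$. Hence, with rational coefficients,
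\begin{equation}\label{5.9}
H_4(Z)\cong H_1(N^\circ,\p_0;\underline{Ml}(g))
\cong H^1(N^\circ,\p N;\underline{Ml}(g)).
\end{equation}
A class is represented by tubes over paths in $N$, which may end as
thimbles at the zeros of $t$. Two such cycles in general position meet over
crossings of the paths and over common end points. A crossing contributes a
value of the intersection form of $Ml(g)$, which is determined by $L$. A
common end point contributes the intersection number of two thimbles, which
is a value of $L$ up to a universal sign \cite[Remark 7.6 (i)]{GH18}. So
the intersection form on the groups \eqref{5.9} is determined by $t|_N$ and
$(Ml(g),L)$.

The torsor $K$, with its section $\kappa_0$ over $\p N$, has a class
$$[K]\in H^1(N^\circ,\p N;\underline{Ml}(f)).$$
By \eqref{5.4}, the bundle $\nu$ is glued over $N^\circ$ by the maps
$\exp\Xi(\psi\delta)$, where $\delta$ runs through a cocycle for $[K]$. The
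map $\exp\Xi(\psi\delta)$ has a given logarithm on $\p D$, so it has a
class in
$$H^1\big(D,\p D;(\pi_*\h_\Q)^W\big)=H^3(X'_t,\p X'_t;\Q).$$
This class is given by the jumps of the logarithm. By the proof of lemma
\ref{t5.1} it is Poincar\'e dual to $\psi\delta$, up to a universal sign.
Therefore $c=\pm\psi[K]$ in \eqref{5.9}. Since $\psi$ respects $L$,
\eqref{5.8} shows that $d$ is independent of $g,z,\psi$ and the
$\tilde\omega_{i,\zeta}$.

\medskip
{\bf Step 3:}
Take $g=f$, $z=s$, $\psi=\id$, $\tilde\omega_{i,\zeta}=\omega_{i,\zeta}$
and $k=1$. Then $w_0$ is a unit, because $(e_-,u_r(0))\neq0$. By
\eqref{5.7} it suffices to show that $\tau_1$ has no zero on $N$.

Let $p=(s,t,h)$ be a general point of $N$. For $\zeta$ near $s$ write
$\Phi=\Ad k_p(\zeta)\,h(\zeta)$ with $k_p\in n(h)G_+$. Choose a loop in
$L^+G$ with the same jet of high order at $s$, and call it $k_p$ as well.
Lemma \ref{t5.1} gives $\nu(p)=k_p(\zeta)(\zeta-s)^{-\theta}o$. Put
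$e=\Ad k_p(s)\,e_+=\Ad n(h)\,e_+$. Then $(e_-,e)=1$, and at $\zeta=s$
$$(\p_\zeta\Phi,e)=\big([k_p^{-1}k_p',h]+h',e_+\big)
=\alpha\cdot(k_p^{-1}k_p',e_+).$$
By lemma \ref{t2.2} the Pl\"ucker line of $\nu(p)$ is spanned by
$$(\p_\zeta\Phi,e)|_{\zeta=s}\;v+\alpha\,\frac{e}{\zeta-s}\,v.$$
This vector depends continuously on $(s,t,h)$. The covector which defines
$\tau_1$ takes the value $\alpha(e_-,e)=\alpha_0\neq0$ on it. By
continuity it spans the Pl\"ucker line at every point of $N$, and $\tau_1$
has no zero there. \hfill$\Box$

\section{Torelli results for the compound Du Val singularities}\label{c6}

\noindent
Theorem \ref{t1.2} will follow from the next result, applied twice.

\begin{theorem}\label{t6.1}
In the situation of lemma \ref{t3.1} there is an isomorphism of
$A$-algebras $\sigma_\e:Q(g_\e)\to Q(f_\e)$ with
$$\bar\psi_\e(y\varpi)=\sigma_\e(y)\,\bar\psi_\e(\varpi)\qquad
\textup{for all }y\in Q(g_\e),\ \varpi\in\Omega_{g_\e}.$$
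It satisfies $\sigma_\e(g_\e)=f_\e$.
\end{theorem}

\noindent{\bf Proof:}
We identify $\Omega_{f_\e}$ with $Q(f_\e)$ by a volume form. Fix good
coordinates $s$ and $z$. Let $k$ be such that $\bar\psi_\e(\varpi_k)$ is a
unit. By theorem \ref{t5.4} and \eqref{5.7}, $\hat\tau_1$ has no zero on
any of the surfaces $N$ with small $\alpha_0\neq0$. By \eqref{5.6} it has
none on $C-\{0\}$. So it has no zero in a punctured neighborhood of
$0\in R$.

By lemma \ref{t4.2} (a), $\hat\tau_2/\hat\tau_1$ is holomorphic at $0$. By
\eqref{5.6} its restriction to $C$ is
$2(w_1^2-w_0w_2)/(w_0\,\p_sf_\e)$. Hence
$w_1^2-w_0w_2\in\p_sf_\e\cdot\OO_C$. This says
\begin{equation}\label{6.1}
\bar\psi_\e(z\varpi)^2=\bar\psi_\e(\varpi)\,\bar\psi_\e(z^2\varpi)
\qquad\textup{in }Q(f_\e)
\end{equation}
for $\varpi=\varpi_k$.

The map $(\xi_j)_{j<l}\mapsto\varpi_k\in\Omega_{g_\e}$ is a submersion at
$0$ if $l$ is large. Indeed, the image of its derivative is the
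$A\{z\}$-submodule generated by the forms
$\sum_i(e_-,[\xi,u_i])\,m_i\,dx\,dz$ with $\xi\in\g$. The quotient
$\Omega_{g_\e}/(z,\e)$ is spanned by the $m_i\,dx\,dz$ and is killed by
$g$. So lemma \ref{t2.3} and Nakayama's lemma apply.

The condition that $\bar\psi_\e(\varpi)$ is a unit is open and dense. Thus
\eqref{6.1} holds on a nonempty open set of forms $\varpi$. It is a
polynomial identity, so it holds for all $\varpi$. By lemma \ref{t4.1} it
holds for all Du Val coordinates $z$. Their jets form a nonempty open set,
so \eqref{6.1} holds for all $z\in\m$.

Fix a generator $\varpi$ such that $\bar\psi_\e(\varpi)$ is a unit, and
put $\sigma_\e(y)=\bar\psi_\e(y\varpi)/\bar\psi_\e(\varpi)$. This map is
$A$-linear and bijective, and $\sigma_\e(1)=1$. By \eqref{6.1},
$\sigma_\e(z^2)=\sigma_\e(z)^2$ for $z\in\m$. By polarization $\sigma_\e$
is multiplicative. The last claim follows from lemma \ref{t3.1}.
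\hfill$\Box$

\medskip
\noindent{\bf Proof of theorem \ref{t1.2}:}
We are free to replace $g$ by $g\circ\varphi$ and $\psi$ by
$\varphi_{hom}^{-1}\circ\psi$, for any coordinate change $\varphi$. Let
$x_1,\ldots,x_4$ be coordinates on $\C^4$.

\medskip
{\bf Step 1:}
Theorem \ref{t6.1} with $q=q'=0$ gives an algebra isomorphism
$\sigma:Q(g)\to Q(f)$ with $\sigma(g)=f$. It lifts to an automorphism of
$\OO$. So we can assume $J(g)=J(f)=:J$ and $\sigma=\id$. Then
$$g-f=\sum_i\eta_i\,\p_if\qquad\textup{with }\eta_i\in\OO.$$

\medskip
{\bf Step 2:}
Now \eqref{3.2} holds for $q=q'=x_j$. The resulting isomorphism
$\sigma_\e$ lifts the identity, so $\sigma_\e(x_i)=x_i+\e v_i$ for some
$v_i\in\OO$. As $\e J=0$ in $Q(f_\e)$, we get $\sigma_\e(g_\e)=g+\e x_j$.
But $\sigma_\e(g_\e)=f+\e x_j$. So in $Q(f_\e)$
$$0=g-f=\sum_i\eta_i\,\p_if=-\e\,\eta_j.$$
Since $Q(f_\e)$ is free over $A$, this means $\eta_j\in J$. It holds for
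every $j$, so $g-f\in J^2$.

\medskip
{\bf Step 3:}
Put $f_u=f+u(g-f)$. Then $J(f_u)\subset J$. Equality is expressed by the
nonvanishing of a determinant on $J/\m J$. So it holds for all but finitely
many $u\in\C$, and for $u=0$ and $u=1$. Choose a path from $0$ to $1$ along
which it holds. There $\p_uf_u\in J\cdot J(f_u)$. So the family is
trivialized by the flow of a vector field with coefficients in $J$. This
flow acts trivially on $\OO/J$. Hence we can assume $g=f$ and $\sigma=\id$.

\medskip
{\bf Step 4:}
Now $\bar\psi$ is multiplication by a unit $w\in Q(f)$. It respects the
residue pairing, so $w^2=1$, and $w=\pm1$. After replacing $\psi$ by
$\pm\psi$, it acts trivially on $\Omega_f$. By (B3) it is unipotent and of
finite order. So it is the identity. \hfill$\Box$

\section{$\mu$-homotopy classes and the singularities of small modality}
\label{c7}

\noindent
To deduce theorem \ref{t1.3} we must know that all members of a
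$\mu$-homotopy class are of cDV type if one of them is. Let $\Ord(f)$ be
the set of finite orders of $f\circ\gamma$, where
$\gamma:(\C,0)\to(\C^{n+1},0)$ runs through all arcs. Its minimum is the
multiplicity of $f$. The following statement is what the proof of
equimultiplicity by Fern\'andez de Bobadilla and Pe\l ka gives, together
with a result of McLean.

\begin{theorem}[\cite{FP24}, \cite{Mc19}]\label{t7.1}
$\Ord(f)$ is constant in $\mu$-constant families.
\end{theorem}

We recall the deduction. Consider the Floer homology of the $m$-th iterate
of the monodromy, on Milnor fibers of a fixed radius. It is constant in a
$\mu$-constant family, and it is the limit of a spectral sequence with the
same first page as in \cite[Theorem 1.2]{Mc19}. See \cite[section 8]{FP24}
and the summary in \cite[section 1.1]{FP24}. McLean deduces from this page
that the limit is nonzero if and only if some exceptional divisor of an
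$m$-separating resolution has multiplicity dividing $m$
\cite[Corollary 1.3]{Mc19}. Here {\it $m$-separating} means that two
divisors which meet have multiplicities with sum $>m$. So the condition
says $m\in\Ord(f)$.

\begin{lemma}\label{t7.2}
Being of cDV type is constant in $\mu$-constant families.
\end{lemma}

\noindent{\bf Proof:}
Near a given member, split off its Morse part from the whole family. The
remaining family has multiplicity $\geq3$ at this member, hence at all
nearby members by theorem \ref{t7.1}. So the corank is constant.

By the classification of cDV singularities \cite{Re87}, the singularities
which are not of cDV type are exactly those in table \eqref{1.1}. So it
remains to treat germs $f(x,y,z)$ of multiplicity $3$. We claim that such a
germ is of cDV type if and only if $\Ord(f)$ contains $4$ or $5$.

If the $3$-jet of $f$ is not a cube, then $f$ is of cDV type. The $3$-jet
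defines a cubic curve with a smooth point, and this gives an arc of order
$4$. Otherwise $f$ is right equivalent to $x^3+a(y,z)x+b(y,z)$, with
$\ord a\geq3$ and $\ord b\geq4$. Arcs with $\ord x=1$ have order $3$. Arcs
with $\ord x\geq2$ have order at least $\min(6,2+\ord a,\ord b)$, and the
general one attains this bound. The bound is $4$ or $5$ exactly when $f$ is
not in the last line of \eqref{1.1}. This proves the claim, and theorem
\ref{t7.1} finishes the proof. \hfill$\Box$

\medskip
\noindent{\bf Proof of theorem \ref{t1.3}:}
The case $\mu=1$ is trivial. In the other cases, conjecture \ref{t1.1} (a)
is invariant under stabilization by \cite[Corollary 8.14]{GH18}. The
hypotheses of that corollary on multiplicities hold by theorem \ref{t7.1}.
So we can assume that $f_0$ is a cDV singularity.

Suppose $BL(f,\pm\iota)=BL(g,\pm\iota')$. By lemma \ref{t7.2}, $f$ and $g$
are cDV singularities. Theorem \ref{t1.2} applies to
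$\psi=\iota'^{-1}\circ\iota$ and shows that the two marked singularities
are right equivalent. This proves part (a), and part (b) follows.

It remains to check the bounds in table \eqref{1.1}. Up to stabilization,
the singularities in its three lines deform to semiquasihomogeneous
singularities with the weights of
$$x^3+y^3+z^3+w^3,\qquad x^4+y^4+z^4,\qquad x^3+y^6+z^6.$$
A monomial basis of the Jacobi algebra contains respectively $5$, $10$ and
$21$ monomials of weighted degree $\geq1$. So the $\mu$-constant strata
have at least these dimensions. The modality is the dimension of the
$\mu$-constant stratum \cite{Ga74}, and it does not increase under
deformation. This gives the bounds. \hfill$\Box$

\begin{thebibliography}{AGV88}

\bibitem[AGV88]{AGV88} V.I. Arnold, S.M. Gusein-Zade, A.N. Varchenko:
Singularities of differentiable maps, volume II. Birkh\"auser, 1988.

\bibitem[BF01]{BF01} D. Ben-Zvi, E. Frenkel: Spectral curves, opers and
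integrable systems. Publ. Math. IH\'ES {\bf 94} (2001), 87--159.

\bibitem[DDP07]{DDP07} D.-E. Diaconescu, R. Donagi, T. Pantev: Intermediate
Jacobians and ADE Hitchin systems. Math. Res. Lett. {\bf 14} (2007),
745--756.

\bibitem[Fa73]{Fa73} J. Fay: Theta functions on Riemann surfaces. Lecture
Notes in Math. 352, Springer, 1973.

\bibitem[FP24]{FP24} J. Fern\'andez de Bobadilla, T. Pe\l ka: Symplectic
monodromy at radius zero and equimultiplicity of $\mu$-constant families.
Ann. of Math. {\bf 200} (2024), 153--299. arXiv:2204.07007.

\bibitem[Ga74]{Ga74} A.M. Gabrielov: Bifurcations, Dynkin diagrams, and
modality of isolated singularities. Funct. Anal. Appl. {\bf 8} (1974),
94--98.

\bibitem[GH17]{GH17} F. Gauss, C. Hertling: $\mu$-constant monodromy groups
and Torelli results for marked singularities, for the unimodal and some
bimodal singularities. arXiv:1511.08660.

\bibitem[GH18]{GH18} F. Gauss, C. Hertling: $\mu$-constant monodromy groups
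and Torelli results for the quadrangle singularities and the bimodal
series. J. Singul. {\bf 18} (2018), 119--214. arXiv:1710.03507.

\bibitem[He93]{He93} C. Hertling: Analytische Invarianten bei den
unimodularen und bimodularen Hyperfl\"achensingularit\"aten. Bonner Math.
Schriften 250, 1993.

\bibitem[He98]{He98} C. Hertling: Brieskorn lattices and Torelli type
theorems for cubics in $\P^3$ and for Brieskorn--Pham singularities with
coprime exponents. In: Singularities, Progr. Math. 162, Birkh\"auser, 1998.

\bibitem[He02]{He02} C. Hertling: Frobenius manifolds and moduli spaces for
singularities. Cambridge Tracts in Math. 151, 2002.

\bibitem[He02b]{He02b} C. Hertling: Generic Torelli for
semiquasihomogeneous singularities. In: Trends in singularities,
Birkh\"auser, 2002.

\bibitem[He11]{He11} C. Hertling: $\mu$-constant monodromy groups and
marked singularities. Ann. Inst. Fourier {\bf 61} (2011), 2643--2680.

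\bibitem[Ko59]{Ko59} B. Kostant: The principal three-dimensional subgroup
and the Betti numbers of a complex simple Lie group. Amer. J. Math.
{\bf 81} (1959), 973--1032.

\bibitem[Ko63]{Ko63} B. Kostant: Lie group representations on polynomial
rings. Amer. J. Math. {\bf 85} (1963), 327--404.

\bibitem[Lo75]{Lo75} E. Looijenga: A period mapping for certain
semi-universal deformations. Compositio Math. {\bf 30} (1975), 299--316.

\bibitem[Ma59]{Ma59} T. Matsusaka: On a characterization of a Jacobian
variety. Mem. Coll. Sci. Univ. Kyoto Ser. A {\bf 32} (1959), 1--19.

\bibitem[Mc19]{Mc19} M. McLean: Floer cohomology, multiplicity and the log
canonical threshold. Geom. Topol. {\bf 23} (2019), 957--1056.

\bibitem[PS86]{PS86} A. Pressley, G. Segal: Loop groups. Oxford University
Press, 1986.

\bibitem[Re87]{Re87} M. Reid: Young person's guide to canonical
singularities. Proc. Sympos. Pure Math. {\bf 46}, part 1 (1987), 345--414.

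\bibitem[Sa83]{Sa83} M. Saito: On the exponents and the geometric genus of
an isolated hypersurface singularity. Proc. Sympos. Pure Math. {\bf 40},
part 2 (1983), 465--472.

\bibitem[Sa91]{Sa91} M. Saito: Period mapping via Brieskorn modules. Bull.
Soc. Math. France {\bf 119} (1991), 141--171.

\bibitem[Sch83]{Sch83} J. Scherk: A propos d'un th\'eor\`eme de Mather et
Yau. C. R. Acad. Sci. Paris {\bf 296} (1983), 513--515.

\bibitem[SW85]{SW85} G. Segal, G. Wilson: Loop groups and equations of KdV
type. Publ. Math. IH\'ES {\bf 61} (1985), 5--65.

\end{thebibliography}

\end{document}
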